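\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb,mathtools,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Payne-P\'olya-Weinberger conjecture in high dimensions]{On the Payne-P\'olya-Weinberger conjecture for consecutive Dirichlet eigenvalues in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Write $\lambda_1\le\lambda_2\le\cdots$ for the Dirichlet eigenvalues of a bounded open set in $\R^n$. We prove the sharp Payne-P\'olya-Weinberger inequality
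$$
\frac{\lambda_{m+1}}{\lambda_m}\le\frac{j_{n/2,1}^2}{j_{n/2-1,1}^2}
$$
for all $m\le(1-o(1))n$ as $n\to\infty$. Thus, for every index $m$, the conjecture holds in all but finitely many dimensions. For every $n$ and every $m$, we also prove it when $\lambda_m/\lambda_1$ lies in a neighborhood of $1$ that does not depend on $m$. Both results come from a reduction to the case $m=1$ that loses nothing in the constant: if $\lambda_m-\lambda_1\le10^{-4}(\lambda_{m+1}-\lambda_1)$, then some subdomain $D$ satisfies $\lambda_1(D)\le\lambda_m$ and $\lambda_2(D)\ge\lambda_{m+1}$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $n\ge2$ and let $\Omega\subset\R^n$ be a bounded open set. We call $\Omega$ a domain if it is connected, and we assume no regularity of its boundary. The eigenvalues of
$$
-\Delta u=\lambda u\quad\text{in }\Omega,\qquad u\in H_0^1(\Omega),
$$
repeated according to multiplicity, are denoted by $0<\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots$. For a ball, the quotient $\lambda_2/\lambda_1$ equals
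$$
C_n\coloneqq j_{n/2,1}^2/j_{n/2-1,1}^2,
$$
where $j_{p,1}$ is the first positive zero of the Bessel function $J_p$.

The bound $\lambda_{m+1}/\lambda_m\le1+4/n$ goes back to Payne, P\'olya and Weinberger \cite{PPW} for $n=2$ and to Thompson \cite{Th} in higher dimensions. The following conjecture on the best constant was made in \cite{PPW} for the plane; see \cite{As99,ABLW} for the general form.

\begin{conjecture}[Payne-P\'olya-Weinberger conjecture]\label{conj}
For every bounded domain $\Omega\subset\R^n$ and every $m\ge1$,
\begin{equation}\label{ppw}
\lambda_{m+1}(\Omega)\le C_n\lambda_m(\Omega).
\end{equation}
\end{conjecture}

Ashbaugh and Benguria \cite{AB92,AB92b} settled the case $m=1$, that is,
\begin{equation}\label{AB}
\lambda_2(D)\le C_n\lambda_1(D)\quad\text{for every bounded domain }D\subset\R^n.
\end{equation}
They obtained the cases $m=2,3$ from the two nodal domains of a second eigenfunction \cite{AB91,AB93}. The case $m=4$ was proved recently by Song and Zhang \cite{SZ} and, independently, by Shi \cite{Shi}, in both papers through a degree argument. Huang, Song, Zhou and Zou \cite{HSZZ} proved the conjecture for all $m$ when $n=2$. In each of these results, either the index is at most four or the dimension is two.

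Our main result allows the index and the dimension to grow together.

\begin{theorem}\label{main}
For every $\delta\in(0,1)$ there is $n_0(\delta)$ with the following property. If $n\ge n_0(\delta)$ and
$$
1\le m\le(1-\delta)n,
$$
then \eqref{ppw} holds for every bounded open set $\Omega\subset\R^n$. The inequality is strict if $\Omega$ is connected and $m\ge2$.
\end{theorem}

A union of $m$ disjoint congruent balls gives equality in \eqref{ppw}, so the constant is optimal for each $m$. Such a union has $\lambda_m=\lambda_1$. Our second result shows, with no restriction on $n$ or $m$, that no set with $\lambda_m$ close to $\lambda_1$ does better.

\begin{theorem}\label{local}
Let $n\ge2$, $m\ge1$, and let $\Omega\subset\R^n$ be a bounded open set with
\begin{equation}\label{near}
\lambda_m(\Omega)\le\bigl(1+10^{-4}(C_n-1)\bigr)\lambda_1(\Omega).
\end{equation}
Then \eqref{ppw} holds. The inequality is strict if $\Omega$ is connected and $m\ge2$.
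\end{theorem}

Both theorems rest on the following statement, which turns a gap above the $m$-th eigenvalue into a gap above the first eigenvalue of a subdomain.

\begin{theorem}[Subdomain inequality]\label{sub}
Let $\Omega\subset\R^n$ be a bounded domain and let $m\ge2$. If
\begin{equation}\label{cluster}
\lambda_m(\Omega)-\lambda_1(\Omega)\le10^{-4}\bigl(\lambda_{m+1}(\Omega)-\lambda_1(\Omega)\bigr),
\end{equation}
then there is a domain $D\subset\Omega$ such that
$$
\lambda_1(D)<\lambda_m(\Omega)\qquad\text{and}\qquad\lambda_{1+j}(D)\ge\lambda_{m+j}(\Omega)\quad\text{for all }j\ge1.
$$
\end{theorem}

\begin{remark}
Theorem \ref{sub} transfers other sharp inequalities from $m=1$ as well. For instance, applying the reciprocal-gap inequality of Li, Tang and Zhang \cite{LTZ} to $D$ gives, under \eqref{cluster},
$$
\sum_{j=1}^n\frac{\lambda_m(\Omega)}{\lambda_{m+j}(\Omega)-\lambda_m(\Omega)}>\frac{n}{C_n-1}.
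$$
\end{remark}

We do not prove Conjecture \ref{conj} in full. Remark \ref{barrier} explains why our argument stops just below the index $m=n+1$.

Let us describe the method. The proof in \cite{HSZZ} uses explicit trial functions and sharp estimates of Bessel functions. We use \eqref{AB} only as a known result. The idea of applying it to a subdomain comes from \cite{AB93}, and the papers \cite{SZ,Shi} work with the positive and negative parts of linear combinations of eigenfunctions. For large $m$ it is not enough to cut $\Omega$ into two parts and to count two eigenvalues in each. We construct instead a very uneven cut. One part, $D$, has first eigenvalue below $\lambda_m(\Omega)$, while the other part still carries $m-1$ eigenvalues below $\lambda_{m+1}(\Omega)$.

The construction has three steps. First, we find in the span $E$ of the first $m$ eigenfunctions a function whose mass is almost disjoint from that of its orthogonal complement $E'$ in $E$. This step is in the spirit of spectral clustering \cite{LOT,PSZ}. Second, Brouwer's theorem gives one function $u\in E$ whose nodal set roughly bisects $f^2dx$ for all $f\in E'$ at once. This is a variant of Gromov's ham sandwich method, for which see \cite{Fu}. Third, we write $u=v_1-v_2$ with positive supersolutions $v_1,v_2$ and take $D$ in the set $\{v_1>3v_2\}$. To obtain Theorem \ref{main}, we then show that in high dimensions a counterexample with $m\le(1-\delta)n$ must satisfy \eqref{cluster}.

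In Section \ref{sec2} we fix notation and reduce Theorems \ref{main} and \ref{local} to Theorem \ref{sub} and a clustering estimate. Theorem \ref{sub} is proved in Section \ref{sec3}, and the clustering estimate in Section \ref{sec4}.

\section{Reduction to the subdomain inequality}\label{sec2}

Let $\Omega$ be a bounded domain and let $m\ge2$. After a dilation we may assume that $\lambda_{m+1}-\lambda_1=1$. Put
$$
L\coloneqq-\Delta-\lambda_1,\qquad\mu_i\coloneqq\lambda_i-\lambda_1,\qquad\eps\coloneqq\mu_m\in(0,1].
$$
Thus \eqref{cluster} reads $\eps\le10^{-4}$. The non-negative operator $L$ is associated with the form
$$
q(f,g)\coloneqq\int_\Omega(\nabla f\cdot\nabla g-\lambda_1fg)\,dx,\qquad q(f)\coloneqq q(f,f),
$$
on $H_0^1(\Omega)$. Let $\varphi_1>0,\varphi_2,\dots$ be real orthonormal eigenfunctions, let $E$ be the span of $\varphi_1,\dots,\varphi_m$, and let $P$ be the orthogonal projection onto $E$. We write $\norm{\cdot}$ and $\ip{\cdot}{\cdot}$ for the norm and inner product of $L^2(\Omega)$, and $f^\pm=\max\{\pm f,0\}$. On vector-valued functions, operators act componentwise, and $q$ and $\norm{\cdot}^2$ are summed over the components. By the spectral theorem,
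\begin{equation}\label{basic}
q(f)\le\eps\norm f^2\quad(f\in E),\qquad\norm{f-Pf}^2\le q(f)\quad(f\in H_0^1(\Omega)).
\end{equation}

\subsection{Two consequences of positivity}
The first lemma is the classical Picone inequality; see for example \cite{AH}.

\begin{lemma}\label{picone}
Let $\beta\ge0$, and let $v\in C^2(\Omega)$ be positive with $(-\Delta-\lambda_1+\beta)v\ge0$. Then
$$
\norm{\nabla f-f\nabla\log v}^2\le q(f)+\beta\norm f^2\quad\text{for all }f\in H_0^1(\Omega).
$$
For $v=\varphi_1$ and $\beta=0$ there is equality:
\begin{equation}\label{gs}
q(f)=\int_\Omega\varphi_1^2\,|\nabla(f/\varphi_1)|^2\,dx.
\end{equation}
\end{lemma}

\begin{proof}
For $f\in C_0^\infty(\Omega)$, integrate the identity $|\nabla f-f\nabla\log v|^2=|\nabla f|^2-\nabla(f^2/v)\cdot\nabla v$ by parts. This proves both assertions for such $f$. If $f_k\in C_0^\infty(\Omega)$ converge to $f$ in $H^1$, then $\nabla f_k-f_k\nabla\log v$ is therefore a Cauchy sequence in $L^2(\Omega)$. Its limit in $L^2_{\rm loc}(\Omega)$ is $\nabla f-f\nabla\log v$, and the general case follows.
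\end{proof}

For $z\in\R^N$ define $T(z)\coloneqq z\otimes z/|z|\in\R^{N\times N}$, with $T(0)=0$. Then $|T(z)|=|z|$. If $\gamma$ is the angle between $z$ and $z'$, then $T(z)\cdot T(z')=|z||z'|\cos^2\gamma$, and so
$$
2|z-z'|^2-|T(z)-T(z')|^2=(|z|-|z'|)^2+2|z||z'|(1-\cos\gamma)^2\ge0.
$$
Hence $T$ is $\sqrt2$-Lipschitz for every $N$.

\begin{lemma}\label{contraction}
For every $N\ge1$ and every $U\in E^N$,
$$
\bigl\lVert\,|U|-P|U|\,\bigr\rVert^2\le\eps\norm U^2,\qquad\norm{PT(U)}^2\ge(1-2\eps)\norm U^2.
$$
\end{lemma}

\begin{proof}
Let $\Theta$ be $\ell$-Lipschitz and positively homogeneous of degree one. The components of $\Theta(U)$ lie in $H_0^1(\Omega)$, and $\Theta(U)/\varphi_1=\Theta(U/\varphi_1)$. By \eqref{basic} and \eqref{gs},
$$
\norm{\Theta(U)-P\Theta(U)}^2\le q(\Theta(U))\le\ell^2q(U)\le\ell^2\eps\norm U^2.
$$
Take $\Theta(z)=|z|$ and $\Theta=T$.
\end{proof}

\subsection{The clustering estimate}
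The next proposition concerns sequences of domains whose dimension tends to infinity. We suppress the index of the sequence.

\begin{proposition}[Clustering estimate]\label{clustering}
Fix $\delta\in(0,1)$. Consider a sequence of bounded domains $\Omega\subset\R^n$ and indices $m$ such that $n\to\infty$, $2\le m\le(1-\delta)n$, and
\begin{equation}\label{biggap}
\lambda_{m+1}-\lambda_m\ge\frac{4-o(1)}{n}\,\lambda_1.
\end{equation}
Then $\eps=(\lambda_m-\lambda_1)/(\lambda_{m+1}-\lambda_1)\to0$.
\end{proposition}

We now derive the first two theorems from Theorem \ref{sub} and Proposition \ref{clustering}.

\begin{proof}[Proof of Theorems \ref{main} and \ref{local}]
We first reduce to connected sets. We may assume $\lambda_{m+1}(\Omega)>\lambda_m(\Omega)$. Choose a component $\Omega'$ that has $\lambda_m(\Omega)$ as an eigenvalue, and let $m'$ be the number of its eigenvalues not exceeding $\lambda_m(\Omega)$. Then
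$$
1\le m'\le m,\quad\lambda_1(\Omega')\ge\lambda_1(\Omega),\quad\lambda_{m'}(\Omega')=\lambda_m(\Omega),\quad\lambda_{m'+1}(\Omega')\ge\lambda_{m+1}(\Omega).
$$
So $(\Omega',m')$ inherits the hypothesis of either theorem, and \eqref{ppw} for $(\Omega',m')$ implies \eqref{ppw} for $(\Omega,m)$. In view of \eqref{AB}, it remains to exclude
\begin{equation}\label{bad}
\lambda_{m+1}(\Omega)\ge C_n\lambda_m(\Omega),\qquad\Omega\text{ connected},\quad m\ge2.
\end{equation}
Now \eqref{bad} is incompatible with \eqref{cluster}, because Theorem \ref{sub} and \eqref{AB} give
$$
\lambda_{m+1}(\Omega)\le\lambda_2(D)\le C_n\lambda_1(D)<C_n\lambda_m(\Omega).
$$

If \eqref{near} and \eqref{bad} hold, then $\lambda_m-\lambda_1\le10^{-4}(C_n-1)\lambda_1\le10^{-4}(\lambda_{m+1}-\lambda_1)$. This is \eqref{cluster}, so Theorem \ref{local} follows.

If Theorem \ref{main} fails for some $\delta$, then \eqref{bad} holds along a sequence with $n\to\infty$ and $m\le(1-\delta)n$. On the unit ball, the radial operators that give the first two eigenvalues differ by the potential $(n-1)/r^2\ge n-1$. Since $j_{p,1}/p\to1$ as $p\to\infty$ \cite[\S10.21]{DLMF},
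$$
C_n-1\ge\frac{n-1}{j_{n/2-1,1}^2}=\frac{4-o(1)}n.
$$
Thus \eqref{bad} implies \eqref{biggap}. By Proposition \ref{clustering}, \eqref{cluster} holds for large $n$, a contradiction.
\end{proof}

\begin{remark}\label{barrier}
The range of $m$ in Proposition \ref{clustering} is asymptotically optimal. For the unit ball, $\lambda_{n+1}=j_{n/2,1}^2$ and $\lambda_{n+2}=j_{n/2+1,1}^2$. Since $j_{p+1,1}-j_{p,1}\to1$, the ball satisfies \eqref{biggap} with $m=n+1$, but $\eps\to1/2$.
\end{remark}

\section{The proof of the subdomain inequality}\label{sec3}

Throughout this section, $\Omega$ is connected, $m\ge2$ and $\eps\le10^{-4}$.

\subsection{A localized function}

\begin{lemma}\label{atom}
There are $w\in E$ with $\norm w=1$ and a measurable set $S\subset\{w>0\}$ such that
$$
\int_{\Omega\setminus S}w^2\,dx\le4\eps,\qquad\int_Sf^2\,dx\le12\eps\norm f^2\quad\text{for all }f\in E'\coloneqq E\cap w^\perp.
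$$
\end{lemma}

\begin{proof}
Let $\Phi=(\varphi_1,\dots,\varphi_m)$ and $\rho=|\Phi|>0$. For $y\in\Omega$, the function $w_y\coloneqq\Phi\cdot\Phi(y)/\rho(y)$ is a unit vector of $E$. The kernel of $P$ is $\Phi(x)\cdot\Phi(y)$, so Lemma \ref{contraction} gives
$$
(1-2\eps)m\le\norm{PT(\Phi)}^2=\iint\frac{(\Phi(x)\cdot\Phi(y))^3}{\rho(x)\rho(y)}\,dx\,dy=\int_\Omega\rho(y)^2\int_\Omega\frac{w_y^3}{\rho}\,dx\,dy.
$$
Since $\int\rho^2=m$, some $w=w_y$ satisfies $\int w^3/\rho\ge1-2\eps$. In terms of $t\coloneqq w/\rho\in[-1,1]$, this says
$$
\int_\Omega w^2(1-t)\,dx\le2\eps.
$$
Take $S=\{t\ge1/2\}$. The first estimate is immediate. The function $\rho^2$ is the sum of the squares of any orthonormal basis of $E$, so $f^2\le(\rho^2-w^2)\norm f^2$ pointwise for $f\in E'$. On $S$ we have
$$
\rho^2-w^2=w^2(1-t)\frac{1+t}{t^2}\le6w^2(1-t),
$$
and the second estimate follows.
\end{proof}

Let $P'$ be the orthogonal projection onto $E'$. If $g=|U|$ with $U\in(E')^N$, then splitting the integral between $S$ and its complement gives $|\ip gw|\le(\sqrt{12}+2)\sqrt\eps\,\norm g$. Together with Lemma \ref{contraction} and $1+(\sqrt{12}+2)^2<36$, this yields
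\begin{equation}\label{lattice}
\norm{g-P'g}\le6\sqrt\eps\,\norm g\qquad\text{whenever }g=|U|,\ U\in(E')^N.
\end{equation}

\subsection{Simultaneous bisection}
To bisect $f^2dx$ exactly for all $f\in E'$ would impose $m(m-1)/2$ conditions, and we have only $m-1$ parameters. Property \eqref{lattice} makes an approximate bisection possible.

\begin{proposition}\label{bisect}
There is $u\in E\setminus\{0\}$ such that
\begin{align}
\int_{\{u<0\}}f^2\,dx&\ge\frac14\norm f^2\quad\text{for all }f\in E',\label{lower}\\
\int_{\{u<0\}}f^2\,dx&\le\frac45\norm f^2\quad\text{for all }f\in E.\label{upper}
\end{align}
\end{proposition}

\begin{proof}
For $v\in E'$ put $u=w+v$, and define a symmetric operator $M$ on $E'$ by
$$
\ip{Mf}{f}=\int_\Omega\sgn(u)f^2\,dx.
$$
The function $u$ is real analytic and not identically zero on the connected set $\Omega$. Its zero set thus has measure zero, and $M$ depends continuously on $v$ by dominated convergence. Let $A_\pm$ be the positive part of the symmetric operator $\pm M-\frac12I$. Fix an orthonormal basis $e_1,\dots,e_{m-1}$ of $E'$ and set
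$$
g_\pm\coloneqq\Bigl(\sum_i(A_\pm e_i)^2\Bigr)^{1/2},\qquad X(v)\coloneqq P'(g_+-g_-).
$$
Then $X:E'\to E'$ is continuous. We have $\norm{g_\pm}^2=\tr A_\pm^2$ and
$$
\pm\int_\Omega\sgn(u)g_\pm^2\,dx=\pm\tr(MA_\pm^2)\ge\tfrac12\norm{g_\pm}^2.
$$
Consequently,
\begin{equation}\label{bias}
\norm{g_\pm}_{L^2(\{\pm u>0\})}\ge\tfrac{\sqrt3}2\norm{g_\pm},\qquad\norm{g_\pm}_{L^2(\{\pm u<0\})}\le\tfrac12\norm{g_\pm}.
\end{equation}

Let $\Pi$ be the nearest point projection of $E'$ onto the ball $\{\norm v\le6\}$. By Brouwer's theorem, the map $v\mapsto\Pi(v-X(v))$ has a fixed point $v$ in this ball. At that point,
$$
X(v)=-sv\quad\text{for some }s\ge0,\qquad\text{and}\quad s=0\text{ unless }\norm v=6.
$$
Put $G=\norm{g_+}+\norm{g_-}$. We claim that $G=0$. In both cases $6s\le\norm{X(v)}\le G$. Since $-sv=-su+sw$, it follows from \eqref{lattice} that
$$
g_+-g_-=-su+r,\qquad\norm r\le\Bigl(\frac16+6\sqrt\eps\Bigr)G\le0.23\,G.
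$$
Hence $g_+\le g_-+|r|$ on $\{u>0\}$ and $g_-\le g_++|r|$ on $\{u<0\}$. By \eqref{bias},
$$
\tfrac{\sqrt3}2\norm{g_\pm}\le\tfrac12\norm{g_\mp}+\norm r_{L^2(\{\pm u>0\})}.
$$
Adding these two inequalities, we get
$$
0.36\,G\le\tfrac{\sqrt3-1}2\,G\le\sqrt2\,\norm r\le0.33\,G.
$$
So $G=0$. Therefore $A_\pm=0$ and $-\frac12I\le M\le\frac12I$, which means
\begin{equation}\label{both}
\tfrac14\norm f^2\le\int_{\{u<0\}}f^2\,dx\le\tfrac34\norm f^2\qquad(f\in E').
\end{equation}
This contains \eqref{lower}.

On $S\cap\{u<0\}$ we have $0<w<|v|$. By Lemma \ref{atom},
$$
\int_{\{u<0\}}w^2\,dx\le4\eps+12\eps\norm v^2\le436\eps<\tfrac1{20}.
$$
For $f\in E'$ and $c\in\R$, this estimate, \eqref{both} and the Cauchy-Schwarz inequality give
$$
\norm{f+cw}_{L^2(\{u<0\})}^2\le\Bigl(\sqrt{\tfrac34}\,\norm f+\sqrt{\tfrac1{20}}\,|c|\Bigr)^2\le\tfrac45\bigl(\norm f^2+c^2\bigr),
$$
which is \eqref{upper}.
\end{proof}

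\subsection{Construction of the subdomain}
Let $u$ be given by Proposition \ref{bisect}. Since $E'\ne\{0\}$, \eqref{lower} and \eqref{upper} show that $u$ takes both signs. Define
$$
Q(f,g)\coloneqq q(f,g)-\eps\ip fg=\int_\Omega(\nabla f\cdot\nabla g-\lambda_mfg)\,dx,\qquad h\coloneqq(\eps-L)u\in E,
$$
and $Q(f)=Q(f,f)$. Then $Q(u,f)=-\ip hf$ for all $f\in H_0^1(\Omega)$. On $E$ we have $0\le\eps-L\le\eps$, and therefore
\begin{equation}\label{slack}
Q(u)=-\ip hu\le-\eps^{-1}\norm h^2.
\end{equation}
All errors below are bounded by absolute multiples of $\norm h^2$, and the factor $\eps^{-1}$ will absorb them.

Applying \eqref{upper} to $Pu^-$ gives $\norm{Pu^-}^2=\ip{u^-}{Pu^-}\le\sqrt{4/5}\,\norm{u^-}\norm{Pu^-}$. By \eqref{basic}, $q(u^-)\ge\frac15\norm{u^-}^2$. Hence
$$
\bigl(\tfrac15-\eps\bigr)\norm{u^-}^2\le Q(u^-)=-Q(u,u^-)=\ip h{u^-},
$$
and so
\begin{equation}\label{uminus}
0<\norm{u^-}\le6\norm h.
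\end{equation}

Fix $\beta=1/40$ and put
$$
k_1\coloneqq(\beta+\eps)u^++h^-,\qquad k_2\coloneqq(\beta+\eps)u^-+h^+,\qquad v_i\coloneqq(L+\beta)^{-1}k_i\in H_0^1(\Omega).
$$
Since $k_1-k_2=(L+\beta)u$, we have $u=v_1-v_2$. Each $k_i$ is non-negative, non-zero and locally Lipschitz. The operator $(L+\beta)^{-1}=\int_0^\infty e^{-t(L+\beta)}dt$ preserves positivity. Interior Schauder estimates and the strong maximum principle thus show that $v_i\in C^2(\Omega)$ and $v_i>0$. By \eqref{uminus}, $\norm{k_2}\le\frac65\norm h$. The spectral theorem and $\mu/(\mu+\beta)^2\le1/(4\beta)$ now give
\begin{equation}\label{v2}
\norm{v_2}\le48\norm h,\qquad q(v_2)\le15\norm h^2.
\end{equation}
Define
$$
z\coloneqq v_1-3v_2=u-2v_2,\qquad D_0\coloneqq\{x\in\Omega:z(x)>0\}.
$$

\begin{lemma}\label{inside}
The open set $D_0$ is non-empty, and $\lambda_1(D_0)<\lambda_m(\Omega)$.
\end{lemma}

\begin{proof}
By \eqref{slack} and \eqref{v2},
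$$
Q(z)=Q(u)+4\ip h{v_2}+4Q(v_2)\le(-\eps^{-1}+192+60)\norm h^2.
$$
Moreover $z^-\le u^-+2v_2$, so $\norm{z^-}\le102\norm h$. As $q\ge0$, we get $-Q(z^-)\le\eps\norm{z^-}^2\le2\norm h^2$. Since $h\ne0$ by \eqref{uminus},
$$
Q(z^+)=Q(z)-Q(z^-)\le(254-\eps^{-1})\norm h^2<0.
$$
Finally, $z\in H_0^1(\Omega)\cap C(\Omega)$ implies $z^+\in H_0^1(D_0)$; see for example \cite[Lemma 2.2]{Shi}. Rayleigh's principle completes the proof.
\end{proof}

\begin{lemma}\label{outside}
There is a subspace $V\subset H_0^1(\Omega)$ of dimension $m-1$ such that every $g\in V$ vanishes on $D_0$ and satisfies $q(g)\le0.91\norm g^2$.
\end{lemma}

\begin{proof}
Let $\tau=\log(v_1/v_2)$ and $\chi=\min\{1,(1-\tau)^+\}$. Then $\chi$ is locally Lipschitz and $|\nabla\chi|\le|\nabla\tau|$. It equals $1$ on $\{u<0\}=\{\tau<0\}$ and vanishes on $D_0=\{\tau>\log3\}$. Lemma \ref{picone} applies to both $v_1$ and $v_2$. Since
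$$
f\nabla\tau=(\nabla f-f\nabla\log v_2)-(\nabla f-f\nabla\log v_1),
$$
we obtain
\begin{equation}\label{tau}
\norm{f\nabla\tau}\le2\bigl(q(f)+\beta\norm f^2\bigr)^{1/2}\qquad(f\in H_0^1(\Omega)).
\end{equation}
By \eqref{tau} and the density of $C_0^\infty(\Omega)$, multiplication by $\chi$ maps $H_0^1(\Omega)$ into itself. Take $V=\{\chi f:f\in E'\}$. For $f\in E'$, \eqref{lower} gives $\norm f\le2\norm{\chi f}$, so $\dim V=m-1$. By \eqref{gs}, \eqref{basic} and \eqref{tau},
$$
q(\chi f)^{1/2}\le q(f)^{1/2}+\norm{f\nabla\chi}\le3(\eps+\beta)^{1/2}\norm f\le6(\eps+\beta)^{1/2}\norm{\chi f}.
$$
It remains to note that $36(\eps+\beta)<0.91$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{sub}]
Let $j\ge1$, and let $W$ be the span of the first $j+1$ eigenfunctions of $D_0$, extended by zero. The functions in $V$ and their gradients vanish on the open set $D_0$. The functions in $W$ and their gradients vanish almost everywhere outside $D_0$. So $V$ and $W$ are orthogonal both in $L^2$ and with respect to $q$, and $\dim(V\oplus W)=m+j$. By the min-max principle,
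$$
\lambda_{m+j}(\Omega)\le\max\{\lambda_1(\Omega)+0.91,\ \lambda_{1+j}(D_0)\}.
$$
Since $\lambda_{m+j}(\Omega)\ge\lambda_1(\Omega)+1$, we conclude that $\lambda_{m+j}(\Omega)\le\lambda_{1+j}(D_0)$. Let $D$ be a component of $D_0$ with $\lambda_1(D)=\lambda_1(D_0)$. Then $\lambda_{1+j}(D)\ge\lambda_{1+j}(D_0)$, and $\lambda_1(D)<\lambda_m(\Omega)$ by Lemma \ref{inside}.
\end{proof}

\section{The proof of the clustering estimate}\label{sec4}

We keep the notation of Section \ref{sec2}, but we no longer assume that $\eps$ is small. The plan is as follows. If $\eps$ does not tend to zero, then the functions $x_j\varphi_1$ have substantial components in $E$. Products of these components give about $n^2$ nearly orthogonal functions of energy below $1$, and $E$ is too small to accommodate them.

\subsection{Sum rules}
As in the classical universal inequalities (see \cite{AB93b,As02}), we expand $x\varphi_1$ in eigenfunctions. Set
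$$
a_i\coloneqq\int_\Omega x\,\varphi_1\varphi_i\,dx\in\R^n,\qquad p_i\coloneqq\frac{\mu_i|a_i|^2}{n}.
$$
For $\xi\in\R^n$, \eqref{gs} gives $\sum_i\mu_i(\xi\cdot a_i)^2=q\bigl((\xi\cdot x)\varphi_1\bigr)=|\xi|^2$. Summing over an orthonormal basis of vectors $\xi$, and taking $\xi=a_i$, gives the first two relations in
\begin{equation}\label{sumrules}
\sum_ip_i=1,\qquad0\le p_i\le\frac1n,\qquad\sum_ip_i\mu_i=\frac{4\lambda_1}n.
\end{equation}
The third one follows from $L(x_j\varphi_1)=-2\partial_j\varphi_1$ and Parseval's identity. Also, for every bounded function $\phi$ on $[0,\infty)$ with $\phi(0)=0$,
\begin{equation}\label{filter}
F_\phi\coloneqq n^{-1/2}\phi(L)(x\varphi_1)\quad\text{satisfies}\quad\norm{F_\phi}^2=\sum_{i\ge2}p_i\frac{\phi(\mu_i)^2}{\mu_i}.
\end{equation}
We shall further use Yang's inequality \cite{Ya,As02}: for every bounded domain in $\R^n$ and every $m\ge1$,
\begin{equation}\label{yang}
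\lambda_{m+1}\le\Bigl(1+\frac4n\Bigr)\frac1m\sum_{i=1}^m\lambda_i.
\end{equation}

\subsection{Quadratic trial functions}

\begin{lemma}\label{quadratic}
Fix a continuous function $\phi$ with compact support in $(0,\infty)$. Along any sequence of bounded domains and indices with $n\to\infty$ and $m=o(n^2)$, we have $\norm{PT(F_\phi)}\to0$.
\end{lemma}

\begin{proof}
\emph{Step 1: a fourth moment bound.} Let $d\sigma=\varphi_1^2\,dx$ and $Kf=\varphi_1^{-1}e^{-L}(\varphi_1f)$. The operator $K$ preserves positivity, satisfies $K1=1$, and is symmetric in $L^2(\sigma)$. Hence it is a contraction of $L^4(\sigma)$. Let $\pi$ be the symmetric probability measure on $\Omega\times\Omega$ with density $\varphi_1(x)e^{-L}(x,y)\varphi_1(y)$.

We use Davies' method of exponential weights \cite{Da}. For a unit vector $\xi$, the function $f_t=e^{\xi\cdot x}e^{-tL}(e^{-\xi\cdot x}\varphi_1)$ satisfies
$$
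\frac12\frac d{dt}\norm{f_t}^2=-q\bigl(e^{-\xi\cdot x}f_t,e^{\xi\cdot x}f_t\bigr)=-q(f_t)+\norm{f_t}^2\le\norm{f_t}^2.
$$
Thus $\iint e^{\xi\cdot(x-y)}d\pi=\ip{\varphi_1}{f_1}\le e$. By Jensen's inequality and $s^4\le24\cosh s$,
\begin{equation}\label{fourth}
\int_\Omega|(I-K)(\xi\cdot x)|^4\,d\sigma\le\iint|\xi\cdot(x-y)|^4\,d\pi\le24e.
\end{equation}

\emph{Step 2: approximation.} Fix $\eta>0$. The quotient $\phi(\mu)/(1-e^{-\mu})$ extends to a continuous function of $e^{-\mu}\in[0,1]$. By the Weierstrass theorem there is a polynomial $R$, depending only on $\phi$ and $\eta$, such that $\psi(\mu)\coloneqq R(e^{-\mu})(1-e^{-\mu})$ satisfies
$$
|\phi(\mu)-\psi(\mu)|\le\eta(1-e^{-\mu})\le\eta\sqrt\mu\qquad(\mu\ge0).
$$
By \eqref{filter}, $\norm{F_\phi-F_\psi}\le\eta$. We have $F_\psi=n^{-1/2}\varphi_1Y$ with $Y=R(K)(I-K)x$. By Step 1 there is a constant $C$, depending only on $R$, such that
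\begin{equation}\label{Y}
\int_\Omega(\xi\cdot Y)^4\,d\sigma\le C|\xi|^4\quad(\xi\in\R^n),\qquad\text{and hence}\qquad\int_\Omega|Y|^4\,d\sigma\le Cn^2.
\end{equation}
Let $H=T(F_\psi)$ on the set $\{|Y|\ge\eta\sqrt n\}$ and $H=0$ elsewhere. Off this set, $|T(F_\psi)|\le\eta\varphi_1$. Since $T$ is $\sqrt2$-Lipschitz,
\begin{equation}\label{approx}
\norm{T(F_\phi)-H}\le(\sqrt2+1)\eta.
\end{equation}

\emph{Step 3: counting dimensions.} By the definition of $H$,
$$
0\le H(x)\cdot H(y)\le\frac{(Y(x)\cdot Y(y))^2}{\eta^2n^2}\,\varphi_1(x)\varphi_1(y).
$$
By \eqref{Y}, $\iint(Y(x)\cdot Y(y))^4\,d\sigma(x)\,d\sigma(y)\le C^2n^2$. The kernel $P(x,y)$ of $P$ has norm $\sqrt m$ in $L^2(\Omega\times\Omega)$. The Cauchy-Schwarz inequality therefore gives
$$
\norm{PH}^2=\iint P(x,y)\,H(x)\cdot H(y)\,dx\,dy\le\frac{C\sqrt m}{\eta^2n}\to0.
$$
With \eqref{approx}, we get $\limsup\norm{PT(F_\phi)}\le(\sqrt2+1)\eta$, and $\eta>0$ was arbitrary.
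\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition \ref{clustering}]
In our normalization, \eqref{biggap} gives
\begin{equation}\label{lam}
\frac{4\lambda_1}n\le1-\eps+o(1).
\end{equation}
Let $\bar\mu$ be the mean of $\mu_1,\dots,\mu_m$. Yang's inequality \eqref{yang} reads $1\le4\lambda_1/n+(1+4/n)\bar\mu$. With \eqref{lam}, this shows that $0\le\eps-\bar\mu\le o(1)$. As $p_i\le1/n$,
\begin{equation}\label{conc}
0\le\sum_{i\le m}p_i(\eps-\mu_i)\le\frac mn(\eps-\bar\mu)\to0.
\end{equation}
Put $\theta=\sum_{i\le m}p_i$, so that $\theta\le m/n\le1-\delta$. Since $\mu_i\ge1$ for $i>m$, \eqref{sumrules}, \eqref{lam} and \eqref{conc} yield
$$
\theta\eps+(1-\theta)-o(1)\le\sum_ip_i\mu_i\le1-\eps+o(1),
$$
that is, $\eps\le\theta(1-\eps)+o(1)$.

Suppose that $\eps\not\to0$. Along a subsequence, $\eps\to\eps_*>0$ and $\theta\to\theta_*\le1-\delta$. Then
$$
0<\eps_*\le\frac{\theta_*}{1+\theta_*}<\frac12,
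$$
and in particular $\theta_*>0$. Fix a continuous function $\phi$ with compact support in $(0,1)$ that equals $1$ on $[\eps_*/2,1/2]$. Since $\mu_{m+1}=1$, we have $F_\phi\in E^n$. Eventually $\eps<1/2$, and by \eqref{conc} the sum of the $p_i$ with $\mu_i<\eps_*/2$ tends to zero. So \eqref{filter} gives $\liminf\norm{F_\phi}^2\ge\theta_*$. By Lemma \ref{contraction},
$$
\liminf\norm{PT(F_\phi)}^2\ge(1-2\eps_*)\theta_*>0.
$$
This contradicts Lemma \ref{quadratic}. Hence $\eps\to0$.
\end{proof}

\end{document}
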